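# Adaptive stochastic Galerkin FEM is instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the loop SOLVE–ESTIMATE–MARK–REFINE for diffusion problems with infinitely many parameters, using a separate finite element mesh for each polynomial coefficient. The loop is driven by two-level error indicators and a volume term. Without any saturation assumption, we prove that the estimator is reliable, that the loop converges linearly, and that it is instance optimal: up to constants, no choice of polynomials and meshes of the same total size has a smaller total error. This holds for every Dörfler parameter in (0,1), in every space dimension, and without coarsening. The same argument proves that the standard adaptive finite element method for the Poisson equation is instance optimal.

## 1. Introduction

We consider

$$-\nabla\cdot(a(x,y)\nabla u)=f\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad y\in\Gamma=[-1,1]^{\mathbb N}.\tag{1}$$

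An adaptive stochastic Galerkin method must select polynomials in $y$ and a mesh for each of them. The basic question is whether the usual adaptive loop makes a near-best selection.

**Previous results for (1).** Eigel, Gittelson, Schwab and Zander [15] proved convergence of a residual-based method with one common mesh. Bespalov, Praetorius, Rocchi and Ruggeri [4] proved that their two-level estimator tends to zero. For convergence of the error they need a *saturation assumption*: one uniform enrichment reduces the error by a fixed factor. Bespalov, Praetorius and Ruggeri extended the estimator to independent meshes [5] and proved optimal algebraic rates under a stronger saturation assumption [6]. The recent work [3] proves plain convergence of a residual-based method, assuming parametric saturation and enforcing compatibility between the meshes.

Bachmayr, Eigel, Eisenmann and Voulis [1] avoid saturation assumptions with a different method, which evaluates residuals in a multilevel frame and refines by several levels per step. Bachmayr, Eisenmann and Voulis [2] proved optimal algebraic rates for that method with small bulk parameters, and near-optimal work for multilevel coefficient expansions.

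**Previous results on instance optimality.** Instance optimality implies optimality for all algebraic rates, and also covers the pre-asymptotic range. It can be enforced by coarsening; compare [7]. Without coarsening, it was proved for the two-dimensional Poisson problem with a modified maximum strategy by Diening, Kreuzer and Stevenson [12], and for higher degrees in [19]. For the Poisson problem in any dimension, optimal rates were recently obtained for all Dörfler parameters by Diening and Storn [13] and for maximum marking by Li [21]. To my knowledge, instance optimality of a finite element loop without coarsening was not known for Dörfler marking, in three dimensions, or for (1).

**New results.** For coefficients that are Lipschitz in $x$, we prove the following.

1. Saturation holds up to an explicit volume term, however different the meshes are (Theorem 1).
2. With this term added to the estimator, the loop converges linearly (Theorem 2) and is instance optimal for every bulk parameter (Theorem 3).
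3. For a class of affine problems containing the benchmark of [4], the error decays at the deterministic rate $N^{-1/d}$ (Corollary 4).
4. The standard residual-based method for the Poisson equation is instance optimal for every dimension, degree and bulk parameter (Theorem 5).

As in [12], optimality refers to error plus oscillation. It is measured by the size of the discrete spaces. In contrast to [2], we do not bound arithmetic work or treat rough coefficients.

## 2. Setting and results

### 2.1 The problem

Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polytope. Let $\pi$ be a product of probability measures on $[-1,1]$ with infinite supports, and let $(P_\nu)$ be the orthonormal product polynomials. Write $v_\nu=\int_\Gamma vP_\nu\,d\pi$. We assume

$$0\ne f\in L^2(D\times\Gamma),\qquad a\in C(\Gamma;W^{1,\infty}(D)),\qquad a\ge a_{\min}>0,\tag{A}$$

where $\Gamma$ has the product topology. Examples are uniformly positive sums $a_0+\sum y_ma_m$ and exponentials $\exp(\sum y_ma_m)$ with $\sum\|a_m\|_{W^{1,\infty}}<\infty$.

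On $\mathbb V=L^2_\pi(\Gamma;H^1_0(D))$ put $B(v,w)=\int_\Gamma\int_Da\nabla v\cdot\nabla w$ and $\|v\|_a^2=B(v,v)$. Let $u\in\mathbb V$ solve (1). Testing with $v/a$ shows that

$$-\Delta u_\nu=G(u)_\nu,\qquad\text{where } G(v):=(f+\nabla a\cdot\nabla v)/a.\tag{2}$$

Unlabelled norms are $L^2$, $\ell^2$ or operator norms, and $\|\cdot\|_K$ is the $L^2(K)$ norm.

### 2.2 Discrete spaces

Let $\mathcal U_0$ be an initial triangulation satisfying the matching condition of [22]. A *mesh* is a conforming refinement of $\mathcal U_0$ by newest vertex bisection. The simplices of generation $j$ form a mesh $\mathcal U_j$, and they satisfy $h_K:=|K|^{1/d}\simeq h_j:=2^{-j/d}$. *Faces* are $(d-1)$-dimensional and not contained in $\partial D$. For a vertex, face or simplex $Q$, let $j(Q)$ be the first $j$ for which $Q$ occurs in $\mathcal U_j$. Let $X(\mathcal T)\subset H^1_0(D)$ be the space of continuous piecewise affine functions on $\mathcal T$.

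A *structure* $\mathbb T$ assigns a mesh $\mathcal T_\nu$ to each of finitely many *active* indices $\nu$. Set

$$\mathbb V(\mathbb T)=\bigoplus_{\nu\text{ active}}X(\mathcal T_\nu)P_\nu,\qquad N(\mathbb T)=\sum_{\nu\text{ active}}\#\mathcal T_\nu .$$

Let $U\in\mathbb V(\mathbb T)$ be the Galerkin solution.

For each $\nu$ we form a tree of *cells* $(\nu,K)$. Its root is $(\nu,D)$, the children of the root correspond to $\mathcal U_0$, and all further children arise by bisection. Activating $\nu$ thus splits the root. We identify $\mathbb T$ with its finite set of split cells. Refinement then means inclusion, and $\#\mathbb T\simeq N(\mathbb T)$.

The *leaves* of $\mathbb T$ are the cells $(\nu,T)$ with $T\in\mathcal T_\nu$, together with the roots of the inactive indices. A refinement of $\mathbb T$ has *depth* at most $k$ if its leaves lie at most $k$ generations below those of $\mathbb T$.

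Unless stated otherwise, constants depend only on $\mathcal U_0$, on $a$, and, for statements about the algorithm, on the marking parameters. In particular they do not depend on $f$.

### 2.3 Indicators

For a vertex $z\notin\partial D$, let $\varphi_z$ be its hat function in $\mathcal U_{j(z)}$, scaled so that $\|\nabla\varphi_z\|=1$. As in the deterministic theory [16], there are two variants, which we treat together.

- **Variant R (element residual).** The *pieces* are the faces of the meshes $\mathcal U_j$, and $\Pi_K=0$.
- **Variant O (oscillation).** The pieces are the faces and the simplices of these meshes, and $\Pi_K$ is the mean value on $K$.

For each piece $Q$, fix a vertex $z_Q$ of least generation in its relative interior. A mesh has *reached* $Q$ if $Q$ is, or is a face of, an element of the mesh or an ancestor of an element. For active $\nu$ let

$$\mathcal N_\nu^+=\{z_Q:\ \mathcal T_\nu\text{ has reached }Q\}\setminus\{\text{vertices of }\mathcal T_\nu\}.$$

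For inactive $\nu$, let $\mathcal N^+_\nu$ be the set of interior vertices of $\mathcal U_0$. The two-level indicators are

$$\tau(\nu,z)=|r_\nu(\varphi_z)|\quad(z\in\mathcal N^+_\nu),\qquad r_\nu(\phi):=\int_D f_\nu\phi-(a\nabla U)_\nu\cdot\nabla\phi .$$

For $d=2$, variant R and active $\nu$, the set $\mathcal N_\nu^+$ consists of the midpoints of interior edges. Up to normalisation, these are the spatial indicators of [5]. For inactive $\nu$, their $\ell^2$ sum is equivalent to the parametric indicator of [5].

The volume terms are

$$\zeta(\nu,K;v)^2=h_K^2\|(1-\Pi_K)G(v)_\nu\|_K^2+h_K^4\big(\|f_\nu\|_K^2+\|(a\nabla v)_\nu\|_K^2\big),$$

$$\zeta(\nu,D;v)^2=2\sum_{K\in\mathcal U_0}\zeta(\nu,K;v)^2 .$$

Let $\zeta(\mathbb T;v)$ be their $\ell^2$ sum over the leaves of $\mathbb T$.

The *items* of $\mathbb T$ are the pairs $(\nu,z)$, with indicator $\tau(\nu,z)$, and the leaves $(\nu,T)$, with indicator $\zeta(\nu,T;U)$. For a set $\mathcal M$ of items, $\eta(\mathcal M)^2=\tau(\mathcal M)^2+\zeta(\mathcal M)^2$ is the sum of their squared indicators. We omit $\mathcal M$ when summing over all items.

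Let $\operatorname{osc}(\nu,K)$ and $\operatorname{osc}(\mathbb T)$ denote $\zeta(\nu,K;u)$ and $\zeta(\mathbb T;u)$ with $\Pi_K$ the mean value. In both variants the *total error* is

$$\mathcal E(\mathbb T)^2=\|u-U\|_a^2+\operatorname{osc}(\mathbb T)^2 .$$

For active indices, the oscillation is of higher order in the mesh size. For inactive indices, the volume term acts as a parametric residual.

### 2.4 The algorithm and the theorems

Fix $0<\theta\le\theta'<1$ and $C_{\rm mark}\ge1$. Start from the structure $\mathbb T_0$ in which only $\nu=0$ is active, with mesh $\mathcal U_0$. For $\ell=0,1,\dots$:

1. Compute $U_\ell$ and the indicators.
2. Choose a set $\mathcal M_\ell$ of items with $\eta_\ell(\mathcal M_\ell)\ge\theta\eta_\ell$, such that $\#\mathcal M_\ell\le C_{\rm mark}\#\mathcal M$ whenever $\eta_\ell(\mathcal M)\ge\theta'\eta_\ell$.
3. Let $\mathbb T_{\ell+1}$ be the coarsest refinement in which every marked leaf is split and, for every marked $(\nu,z)$, the point $z$ is a vertex of the mesh of $\nu$.

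Standard Dörfler marking is the case $\theta=\theta'$.

**Theorem 1 (reliability and saturation).** *For every structure, $\eta\simeq\mathcal E(\mathbb T)$. Moreover, there is $q_{\rm sat}<1$ with*

$$\|u-\widehat U\|_a^2\le q_{\rm sat}\|u-U\|_a^2+\zeta(\mathbb T;U)^2$$

*for the Galerkin solution $\widehat U$ in any closed space containing $\mathbb V(\mathbb T)$ and all $\varphi_zP_\nu$ with $\nu$ active and $z\in\mathcal N^+_\nu$.*

In variant O, this is a counterpart for independent meshes of the theorem of Dörfler and Nochetto [14].

**Theorem 2 (linear convergence).** *There are $C$ and $q<1$ with $\mathcal E(\mathbb T_{\ell+m})\le Cq^m\mathcal E(\mathbb T_\ell)$ for all $\ell,m\ge0$.*

**Theorem 3 (instance optimality).** *There is $C$ such that, for every $\ell$ and every structure $\mathbb T$,*

$$C\,N(\mathbb T)\le N(\mathbb T_\ell)\quad\Longrightarrow\quad\mathcal E(\mathbb T_\ell)\le C\,\mathcal E(\mathbb T).$$

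**Corollary 4.** *Let $d\in\{2,3\}$, $f\in L^2(D)$ and $a=a_0+\sum_{m\ge1}y_ma_m$, with $\sum_{m\ge1}\|a_m\|_\infty<\inf a_0$ and $\sum_{m\ge0}\|\nabla a_m\|_\infty<\infty$. Then*

$$\|u-U_\ell\|_a\lesssim\|f\|\Big(\sum_{j\le\ell}N(\mathbb T_j)\Big)^{-1/d}.$$

The benchmark of [4] is covered, since it has $\|\nabla a_m\|_\infty\lesssim m^{-3/2}$. Up to a constant, the sum bounds the cumulative cost used there.

**Theorem 5 (Poisson equation).** *Consider $-\Delta u=f\in L^2(D)$ with $u\in H^1_0(D)$, in any dimension $d\ge2$. Use Lagrange elements of any degree $p$, the standard residual estimator, and Dörfler marking as in step 2. Bisect each marked element once and form the conforming closure. Then Theorem 3 holds with $N(\mathcal T)=\#\mathcal T$, a constant that also depends on $p$, and*

$$\mathcal E(\mathcal T)^2=\|\nabla(u-U)\|^2+\sum_{T\in\mathcal T}h_T^2\min_{g\in\mathcal P_{p-1}}\|f-g\|_T^2 .$$

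**Some additional term is necessary.** Take $\pi$ uniform, $a=1+y_1/2$, and $f=f(x)\neq0$ orthogonal to $X(\mathcal U_0)$. Suppose only $\nu=0$ is active. For $\nu\ne0$ and $\phi\in X(\mathcal U_0)$, the residual $r_\nu(\phi)$ is a multiple of $\int\nabla U\cdot\nabla\phi=\int f\phi=0$. An algorithm driven by $\tau$ alone therefore never activates another index, although $u$ depends on $y_1$.

**Marking needs only finitely many indicators.** Approximating $f$, $a$, $\nabla a$ and $1/a$ by polynomials in $y$ gives a finitely supported vector $\tilde\eta$ within any prescribed $\ell^2$ distance of the indicator vector. For affine $a$ with known tail bounds, one truncates its series and the Neumann series of $1/a$. Halve the tolerance until it is at most $\delta\|\tilde\eta\|$. By the triangle inequality, a minimal Dörfler set for $\tilde\eta$ with parameter $t\in(0,1)$ satisfies step 2 with $\theta=\frac{t-\delta}{1+\delta}$ and $\theta'=\frac{t+\delta}{1-\delta}$. These values are admissible for small $\delta$.

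## 3. Preliminaries

We use five published facts. They hold for the Lagrange spaces $X^p(\mathcal T)\subset H^1_0(D)$ of any fixed degree. Until Section 9, $p=1$.

**(F1)** [7, 22] The meshes are uniformly shape regular. Starting from $\mathcal U_0$, any $n$ bisections, each followed by conforming closure, create $O(n)$ elements.

**(F2)** [17] Bisecting any set of elements once and forming the closure gives a refinement of uniformly bounded depth.

**(F3)** [23] For $w\in H^1_0(D)$,

$$\operatorname{dist}(w,X^p(\mathcal T))^2:=\min_{v\in X^p(\mathcal T)}\|\nabla(w-v)\|^2\simeq\sum_{T\in\mathcal T}\min_{v\in\mathcal P_p}\|\nabla(w-v)\|_T^2 .$$

**(F4)** [8] For the Poisson equation, the residual estimator is equivalent to the total error of Theorem 5. Starting from any mesh, $m$ Dörfler steps with parameter $\theta\in(0,1]$ reduce it by a factor $Cq^m$, where $q<1$ and $C$ are independent of the mesh and the right-hand side.

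**(F5)** [9] Let $\Phi$ be the set of all Lagrange basis functions of degree at most $p$ of all meshes, at interior nodes, scaled so that $\|\nabla\phi\|=1$. Every $v\in X^p(\mathcal T)$ can be written as $\sum c_\phi\phi$, with $\phi\in\Phi\cap X^p(\mathcal T)$ and $\|c\|\lesssim\|\nabla v\|$. This is the stable decomposition underlying local multigrid.

For a vertex $z$ with $j(z)\ge1$, let $\omega_z$ be the set of simplices of $\mathcal U_{j(z)-1}$ containing $z$. The next lemma is standard; compare [12].

**Lemma 6.** *In any mesh, either all simplices of $\omega_z$ are split and $z$ is a vertex, or none is split and $z$ is not a vertex. Unions and intersections of structures are structures.*

*Proof.* Since $\mathcal U_{j(z)}$ is conforming, every $K\in\omega_z$ is bisected at $z$. If some such $K$ is split in the given mesh, then $z$ is a vertex. If some such $K$ is not split, then $z$ lies in an element without being one of its vertices. Conformity excludes that both occur.

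Conversely, take a finite set of simplices that is closed under taking parents and contains each $\omega_z$ entirely or not at all. Bisect its patches $\omega_z$ in order of generation. Each step bisects all elements around one edge and so preserves conformity. Both properties of the set are preserved by unions and intersections. ∎

In particular, $\varphi_z\in X(\mathcal T)$ for every interior vertex $z$ of $\mathcal T$. These functions form the hierarchical basis of $X(\mathcal T)$.

Shape regularity gives $j(Q)<j(z_Q)\le j(Q)+C$. Hence, for active $\nu$,

$$0<j(z)-j(T)\le C\qquad\text{if }z\in\mathcal N_\nu^+\text{ and }z\in T\in\mathcal T_\nu .\tag{3}$$

The functions $\varphi_z$, $z\in\mathcal N^+_\nu$, therefore have bounded overlap. If $W$ is the Galerkin solution in a space containing the test functions of $\mathcal M$, then $\tau(\nu,z)=|B(W-U,\varphi_zP_\nu)|$ on $\mathcal M$. Consequently

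$$\tau(\mathcal M)\lesssim\|W-U\|_a .\tag{4}$$

This includes $W=u$.

Put $b\xi=(a^{-1}\nabla a\cdot\xi,\ a\xi)$ for $\xi\in\mathbb R^d$, and $h_D=1$. The definition of $\zeta$ gives, for every cell,

$$\sum_{K'\text{ child of }K}\zeta(\nu,K';v)^2\le2^{-2/d}\zeta(\nu,K;v)^2,\tag{5}$$

$$|\zeta(\nu,K;v)-\zeta(\nu,K;w)|\lesssim h_K\|(b\nabla(v-w))_\nu\|_K .\tag{6}$$

Summing (6) gives $|\zeta(\mathbb T;v)-\zeta(\mathbb T;w)|\lesssim\|v-w\|_a$.

We now replace the total error by a sum of terms that each depend on one cell only:

$$\mathcal H(\nu,K)^2=\min_{c\in\mathbb R^d}\|\nabla u_\nu-c\|_K^2+\operatorname{osc}(\nu,K)^2,\qquad\mathcal H(\mathbb T)^2=\sum_{\text{leaves}}\mathcal H(\nu,T)^2 .$$

**Lemma 7.**

*(a) $\mathcal H(\mathbb T)\simeq\mathcal E(\mathbb T)$, and $\operatorname{osc}(\nu,K)\le\zeta(\nu,K;u)\lesssim\mathcal H(\nu,K)$ in both variants.*

*(b) $\mathcal H$ does not increase under refinement, and $\mathcal H(\mathbb T\cap\mathbb T')\le\mathcal H(\mathbb T)+\mathcal H(\mathbb T')$.*

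*(c) For each $\kappa>0$ there is $k$ such that every $\mathbb T$ has a refinement $\mathbb T^\kappa$ of depth at most $k$ with $\mathcal H(\mathbb T^\kappa)\le\kappa\mathcal H(\mathbb T)$.*

*Proof.* (a) By Céa's lemma and Parseval's identity, $\|u-U\|_a^2$ is equivalent to the sum of the squared best approximation errors of the $u_\nu$. For active $\nu$, apply (F3). For inactive $\nu$, note that $\min_c\|\nabla u_\nu-c\|_D=\|\nabla u_\nu\|$, because $\int_D\nabla u_\nu=0$.

For the element bubble $\chi$ of $K$ and any $c$, equation (2) gives $\int_KG(u)_\nu\chi=\int_K(\nabla u_\nu-c)\cdot\nabla\chi$. This bounds the mean of $G(u)_\nu$ and yields $h_K\|G(u)_\nu\|_K\lesssim\mathcal H(\nu,K)$. For $K=D$, sum over $\mathcal U_0$.

(b) Monotonicity follows from (5) and the definition of the minimum. Every leaf of $\mathbb T\cap\mathbb T'$ is a leaf of $\mathbb T$ or of $\mathbb T'$, which gives the inequality.

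(c) For a given $\nu$, activate it if necessary, and then perform $m$ rounds of bisecting every element and forming the closure. Apply (F4) with $\theta=1$ to the Poisson problem (2). Together with (F3) and (5), this shows that the contribution of $\nu$ to $\mathcal H$ shrinks by a factor $Cq^m$ with $q<1$. Choose $m$ so that this factor is at most $\kappa/2$. Do this for finitely many $\nu$, chosen so that the remaining indices contribute at most $\kappa\mathcal H(\mathbb T)/2$. The depth is bounded by (F2). ∎

**Lemma 8.** *Let $\mathbb T'\supset\mathbb T$ have depth at most $k$. Every $w\in\mathbb V(\mathbb T')$ can be written as*

$$w=w^0+\sum c_{\nu z}\varphi_zP_\nu,\qquad w^0\in\mathbb V(\mathbb T),\qquad\|c\|\le C_k\|w\|_a,$$

*with at most $C\#(\mathbb T'\setminus\mathbb T)$ terms in the sum.*

*Proof.* Expand each $w_\nu$ in the hierarchical basis and collect the terms of the old vertices in $w^0$. Each split cell creates boundedly many vertices, which gives the count.

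For newly active $\nu$, use equivalence of norms on $X(\mathcal U_k)$. Otherwise, a new vertex $z$ is the midpoint of an edge $[z',z'']$ contained in some $T\in\mathcal T_\nu$, and

$$c_{\nu z}\varphi_z(z)=w_\nu(z)-\tfrac12\big(w_\nu(z')+w_\nu(z'')\big).$$

An inverse estimate gives $|c_{\nu z}|\le C_k\|\nabla w_\nu\|_T$. Each $T$ contains at most $2^k$ new vertices. ∎

## 4. Reliability and saturation

Fix $\mathbb T$ and put $e=u-U$. For $\phi\in H^1_0(D)$ let

$$r(\phi)=\int_Da\nabla e\cdot\nabla\phi\,dx\in L^2_\pi(\Gamma).$$

Its coefficients are the $r_\nu(\phi)$. We write $|\cdot|$ for the norm of $L^2_\pi(\Gamma)$. A subscript $S$ denotes restriction to the coefficients in an index set $S$.

Call a family $(\phi_i)$ *controlled* if for each $\epsilon>0$ there is $C_\epsilon$, independent of $\mathbb T$ and $f$, with

$$\Big(\sum_i|r(\phi_i)|^2\Big)^{1/2}\le C_\epsilon\eta+\epsilon\|e\|_a .$$

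**Proposition 9.** *The family of all $\varphi_z$, of all generations, is controlled.*

The difficulty is that $r_\nu$ contains gradient jumps from other meshes, which may be arbitrarily finer or coarser than $\mathcal T_\nu$. We construct test functions $\phi$ with a dichotomy: for each $\nu$, either $r_\nu(\phi)$ is already bounded, or $\phi$ is orthogonal to $U_\nu$. Ellipticity then bounds the whole vector $r(\phi)$.

**Lemma 10.** *Let $\phi_i\in H^1_0(D)$ satisfy $\|\nabla\phi_i\|\lesssim1$, and let $S_i$ be index sets. Assume:*

*(i) $\phi_i$ is supported in a patch $\omega_i\subset\mathcal U_{j_i}$ of simplices with a common point, and each simplex belongs to boundedly many patches.*

*(ii) For $\nu\notin S_i$, no cell $(\nu,K)$ with $K\in\omega_i$ is split, and $\int\nabla U_\nu\cdot\nabla\phi_i=0$.*

*(iii) In variant O, $\int_K\phi_i=0$ for all $K\in\omega_i$ whenever $j_i\ge1$.*

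*Then, for every $\epsilon>0$,*

$$\Big(\sum_i|r(\phi_i)|^2\Big)^{1/2}\le C\Big(\sum_i|r(\phi_i)_{S_i}|^2\Big)^{1/2}+C_\epsilon\eta+\epsilon\|e\|_a .\tag{7}$$

*Proof.* Put

$$Z_i^2=\sum_{\nu\notin S_i}\sum_{K\in\omega_i}\zeta(\nu,K;U)^2,\qquad\delta_i=h_{j_i}\|\nabla e\|_{L^2(\omega_i\times\Gamma)} .$$

By (ii), each cell occurring in $Z_i$ is a leaf or a descendant of a leaf. Thus (i) and (5) give $\sum_iZ_i^2\lesssim\eta^2$.

Fix $i$ with $j_i\ge1$ and drop the subscript. Let $s=\int_D\nabla e\cdot\nabla\phi\,dx\in L^2_\pi(\Gamma)$. Let $A$ be multiplication by $a(x_0,\cdot)$, where $x_0$ is the common point of the patch. Lipschitz continuity gives $|r(\phi)-As|\lesssim\delta$. Moreover,

$$a_{\min}|s_S|^2\le(As_S,s_S)=(As,s_S)-(As_{S^c},s_S).$$

Hence $|s_S|\lesssim|(As)_S|+|s_{S^c}|$, and so

$$|r(\phi)|\lesssim|r(\phi)_S|+|s_{S^c}|+\delta .$$

For $\nu\notin S$, conditions (ii) and (2) give $s_\nu=\int G(u)_\nu\phi$. We have $G(u)-G(U)=a^{-1}\nabla a\cdot\nabla e$, and $\|\phi\|\lesssim h_{j}$ by Friedrichs' inequality. Using (iii) to subtract means in variant O, we obtain $|s_{S^c}|\lesssim Z+\delta$. Therefore

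$$|r(\phi_i)|\lesssim|r(\phi_i)_{S_i}|+Z_i+\delta_i .$$

Use this estimate when $j_i\ge J$, for some $J\ge1$. By (i),

$$\sum_{j_i\ge J}\delta_i^2\lesssim\sum_{j\ge J}h_j^2\|e\|_a^2\lesssim h_J^2\|e\|_a^2 .$$

When $j_i<J$, the definition of $r_\nu$ and the $h_K^4$ terms of $\zeta$ give directly $|r(\phi_i)_{S_i^c}|\le C_JZ_i$. Choosing $J$ large in terms of $\epsilon$ proves (7). ∎

*Proof of Proposition 9.*

**Step 1: test functions for pieces.** Put $\psi_Q=\varphi_{z_Q}$ and $m_Q=\int_Q\psi_Q$. Scaling gives

$$m_Q\simeq|Q|^{1/2+\gamma},\qquad\gamma=\tfrac1{2d-2}\ \text{ for faces},\qquad\gamma=\tfrac1d\ \text{ for simplices}.$$

Suppose $Q$ is a face or simplex of $\mathcal U_j$. Then $j(z_Q)>j$. So $\psi_Q$ is supported in the simplices of $\mathcal U_j$ containing $Q$, and it vanishes on all their faces other than $Q$. If $v$ is affine on each of these simplices, integration by parts gives

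$$\int\nabla v\cdot\nabla\psi_Q=\begin{cases}m_Q\,[\partial_nv]_Q&\text{for a face},\\0&\text{for a simplex},\end{cases}\tag{8}$$

where $[\partial_nv]_Q$ is the jump of the normal derivative.

Let $j(Q)\ge1$. A simplex $Q$ has a parent $Q'$. A face $Q$ is either half of a face $Q'$ of $\mathcal U_{j(Q)-1}$, which we call its parent, or it cuts a simplex of $\mathcal U_{j(Q)-1}$ in two and has no parent. Pieces of generation 0 have no parent. Define

$$\phi_Q=\psi_Q-\frac{m_Q}{m_{Q'}}\psi_{Q'},$$

omitting the second term if there is no parent. Its patch $\omega_Q$ consists of the one or two simplices of $\mathcal U_{\max(j(Q)-1,0)}$ containing $Q$. Then (i) holds. Let $S_Q$ be the set of active indices whose mesh has reached $Q$.

If $\nu\notin S_Q$, no simplex of $\omega_Q$ is split, since otherwise one of its children would be $Q$ or have $Q$ as a face. Thus $U_\nu$ is affine on each simplex of $\omega_Q$. For a face $Q$, its jump on $Q$ equals its jump on $Q'$, or is zero if there is no parent. By (8), condition (ii) holds for all pieces.

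If $\nu\in S_Q$, the mesh has reached both $Q$ and $Q'$. Each of $|r_\nu(\psi_Q)|$ and $|r_\nu(\psi_{Q'})|$ is then either an indicator or zero by Galerkin orthogonality. Each vertex equals $z_Q$ for boundedly many $Q$, so

$$\sum_Q|r(\phi_Q)_{S_Q}|^2\lesssim\tau^2 .\tag{9}$$

**Step 2: telescoping.** Let $Q^{(k)}$ be the $k$-th ancestor of $Q$. Summing over the ancestors that exist, we have

$$\psi_Q=\sum_{k\ge0}\frac{m_Q}{m_{Q^{(k)}}}\phi_{Q^{(k)}},\qquad\frac{m_Q}{m_{Q^{(k)}}}\lesssim2^{-k(1/2+\gamma)} .$$

Each piece is the $k$-th ancestor of at most $2^k$ pieces. Hence, separately for faces and for simplices,

$$\Big(\sum_Q|r(\psi_Q)|^2\Big)^{1/2}\lesssim\sum_{k\ge0}2^{-k\gamma}\Big(\sum_Q|r(\phi_Q)|^2\Big)^{1/2}.\tag{10}$$

**Step 3: simplices (variant O only).** For simplices $Q$, the functions $\phi_Q$ satisfy (iii) by construction. By (7), (9) and (10), the family $(\psi_K)$ over all simplices $K$ is controlled.

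It follows that (7) holds without hypothesis (iii). Indeed, apply Lemma 10 to

$$\phi_i-\sum_{K\in\omega_i}\Big(m_K^{-1}\int_K\phi_i\Big)\psi_K .$$

These functions satisfy (iii), and they satisfy (ii) by (8). The coefficients are bounded, so the corrections form a controlled family.

**Step 4: faces.** In both variants, (7), (9) and (10) now show that the family $(\psi_F)$ over all faces $F$ is controlled.

**Step 5: vertices.** If $j(z)=0$, each $|r_\nu(\varphi_z)|$ is zero or an indicator. For $j(z)\ge1$ put

$$\phi_z=\varphi_z-\sum_F\Big(m_F^{-1}\int_F\varphi_z\Big)\psi_F,$$

summing over the faces of $\mathcal U_{j(z)-1}$ that contain $z$. The coefficients are bounded and each face occurs for boundedly many $z$. So $(\varphi_z-\phi_z)$ is controlled.

The function $\phi_z$ is supported in $\omega_z$. Let $S_z$ be the set of active $\nu$ for which $z$ is a vertex of $\mathcal T_\nu$. For $\nu\notin S_z$, Lemma 6 shows that no simplex of $\omega_z$ is split. Then $\int\nabla U_\nu\cdot\nabla\varphi_z=\sum_F[\partial_nU_\nu]_F\int_F\varphi_z$, and (8) gives (ii).

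For $\nu\in S_z$, Galerkin orthogonality gives $r_\nu(\phi_z)=r_\nu(\phi_z-\varphi_z)$. By (7), the family $(\phi_z)$ is controlled, and hence so is $(\varphi_z)$. ∎

*Proof of Theorem 1.* By (4), (6) and Lemma 7(a),

$$\eta\lesssim\mathcal H(\mathbb T)\lesssim\|e\|_a+\eta .$$

It remains to show $\|e\|_a\lesssim\eta$. Take $\mathbb T^\kappa$ from Lemma 7(c), with Galerkin solution $U^\kappa$, and put $w=U^\kappa-U$. Lemma 8 and Proposition 9 give

$$\|w\|_a^2=B(e,w)=\sum c_{\nu z}r_\nu(\varphi_z)\le C_k\|w\|_a\big(C_\epsilon\eta+\epsilon\|e\|_a\big).$$

Therefore

$$\|e\|_a\le\|u-U^\kappa\|_a+\|w\|_a\le C\kappa(\|e\|_a+\eta)+C_kC_\epsilon\eta+C_k\epsilon\|e\|_a .$$

Choose $\kappa$ with $C\kappa\le1/4$, which fixes $k$. Then choose $\epsilon$ with $C_k\epsilon\le1/4$. This proves $\eta\simeq\mathcal E(\mathbb T)$.

For inactive $\nu$ we have $\tau(\nu,z)\lesssim\zeta(\nu,D;U)$. With (4), this gives $\|e\|_a^2\le C(\|\widehat U-U\|_a^2+\zeta(\mathbb T;U)^2)$ for some $C>1$. Pythagoras' identity yields the saturation estimate with $q_{\rm sat}=1-1/C$. ∎

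## 5. Linear convergence

*Proof of Theorem 2.* Given Theorem 1, we can follow [8]. Put $\delta=\|U_{\ell+1}-U_\ell\|_a$, $\zeta_\ell=\zeta(\mathbb T_\ell;U_\ell)$ and $c=1-2^{-2/d}$. The marking rule and (4) give

$$\zeta_\ell(\mathcal M_\ell)^2\ge\theta^2\eta_\ell^2-C\delta^2 .$$

Let $s=c\theta^2/2$. By (5), (6) and Young's inequality,

$$\zeta_{\ell+1}^2\le(1+s)\big(\zeta_\ell^2-c\,\zeta_\ell(\mathcal M_\ell)^2\big)+C\delta^2\le\zeta_\ell^2-s\eta_\ell^2+C_1\delta^2 .$$

Also $\|u-U_{\ell+1}\|_a^2=\|u-U_\ell\|_a^2-\delta^2$. Hence $\Delta_\ell=C_1\|u-U_\ell\|_a^2+\zeta_\ell^2$ satisfies $\Delta_{\ell+1}\le\Delta_\ell-s\eta_\ell^2$. Theorem 1 gives $\Delta_\ell\simeq\eta_\ell^2\simeq\mathcal E(\mathbb T_\ell)^2$, so $\Delta_\ell$ contracts by a fixed factor. ∎

The proof allows arbitrary additional refinement. It therefore also applies when all active indices share one mesh, as in [4].

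## 6. Concentration of the estimator

We show that if splitting $n$ cells would remove almost all of the error, then $O(n)$ items carry almost all of the estimator. Diening and Storn [13] used estimator concentration to remove the smallness condition on $\theta$ for the Poisson problem. To handle unrelated meshes, we work in a multilevel frame, as in [1], and use matrix compression, as in [10].

Call a vector *$n$-sparse* if it has at most $n$ nonzero entries. With $\Phi$ from (F5), define

$$Lc=\sum_\nu\sum_{\phi\in\Phi}c_{\nu\phi}\,\phi P_\nu .$$

Its adjoint with respect to $B$ is $L^*v=(B(v,\phi P_\nu))_{\nu,\phi}$. Let $\mathbf B=L^*L$ be the stiffness matrix.

**Lemma 11.** *The map $L:\ell^2\to\mathbb V$ is bounded. For every $\epsilon>0$ there is a matrix $\widetilde{\mathbf B}$ with at most $C_\epsilon$ nonzero entries per column and $\|\mathbf B-\widetilde{\mathbf B}\|\le\epsilon$.*

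*Proof.* For each $\phi\in\Phi$, fix a mesh for which it is a basis function. Call the largest generation of an element in its support the *level* of $\phi$. A function of level $j$ is piecewise polynomial on $\mathcal U_j$. By shape regularity, its support has diameter $\simeq h_j$, and only boundedly many functions of level $j$ meet a given simplex of $\mathcal U_j$.

Let $v=Lc$ and $w=Lc'$, where $c$ is supported on level $j$ and $c'$ on level $k\ge j$. Integrate by parts on each $K\in\mathcal U_j$ and use inverse and discrete trace inequalities. This gives

$$|B(v,w)|\le C\big(h_j^{-1}+h_j^{-1/2}h_k^{-1/2}\big)\|\nabla v\|\,\|w\|\le C\,2^{-(k-j)/(2d)}\|c\|\,\|c'\|,$$

since $\|\nabla v\|\lesssim\|c\|$ and $\|w\|\lesssim h_k\|c'\|$. The constant is proportional to $\sup_y\|a(\cdot,y)\|_{W^{1,\infty}}$, and positivity of $a$ is not used. Summing over the levels shows that $\mathbf B$, and hence $L$, is bounded.

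By the Stone–Weierstrass theorem, $a$ is a uniform limit of polynomials in finitely many $y_m$ with coefficients in $W^{1,\infty}(D)$. Replace $a$ by such a polynomial and delete the blocks with $|j-k|>J$. By the estimate above, the resulting change in $\mathbf B$ can be made arbitrarily small. The new matrix couples each $\phi$ with boundedly many $\phi'$. By the three-term recurrence, it couples each $\nu$ with boundedly many $\nu'$. ∎

Let $R$ be the Galerkin projection onto $\mathbb V(\mathbb T)$.

**Lemma 12.** *For each $\epsilon>0$ there is $C_\epsilon$, independent of $\mathbb T$, with the following property. If $c$ is $n$-sparse and $w=(I-R)Lc$, then there are $C_\epsilon n$-sparse vectors $c_1,c_2$ with*

$$\|w-Lc_1\|_a+\|L^*w-c_2\|\le\epsilon\|c\| .$$

*Proof.* Let $\mathbf E$ be the coordinate projection onto the pairs $(\nu,\phi)$ with $\phi P_\nu\in\mathbb V(\mathbb T)$. Put $\beta=\|\mathbf B\|$. The self-adjoint operator $M=\beta^{-1}L\mathbf EL^*$ has norm at most 1, maps into $\mathbb V(\mathbb T)$, and vanishes on its $B$-orthogonal complement.

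By (F5), any $v\in\mathbb V(\mathbb T)$ equals $L\mathbf Eg$ for some $g$ with $\|g\|\lesssim\|v\|_a$. Thus

$$\|v\|_a^2=(\mathbf EL^*v,g)\lesssim B(Mv,v)^{1/2}\|v\|_a .$$

So $M\ge c_0>0$ on $\mathbb V(\mathbb T)$, uniformly in $\mathbb T$. It follows that

$$\|(I-R)-(I-M)^m\|\le(1-c_0)^m,\qquad(I-M)^mL=L(I-\beta^{-1}\mathbf E\mathbf B)^m .$$

Set $c_1=(I-\beta^{-1}\mathbf E\widetilde{\mathbf B})^mc$ and $c_2=\widetilde{\mathbf B}c_1$, with $\|\mathbf B-\widetilde{\mathbf B}\|\le\beta$. Both errors are at most

$$C\big((1-c_0)^m+m3^m\|\mathbf B-\widetilde{\mathbf B}\|\big)\|c\| .$$

Choose first $m$ and then $\widetilde{\mathbf B}$, both independently of $\mathbb T$. Each of the $m+1$ multiplications increases the number of nonzero entries by a bounded factor. ∎

**Proposition 13.** *Let $0<\kappa<1$. Suppose $\mathbb T'\supset\mathbb T$ satisfies $\mathcal H(\mathbb T')\le\kappa\mathcal H(\mathbb T)$, and put $n=\#(\mathbb T'\setminus\mathbb T)$. Then there is a set $\mathcal M$ of at most $C_\kappa n$ items of $\mathbb T$ whose complement satisfies*

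$$\eta(\mathcal M^c)\le C_2\,\kappa\,\eta ,$$

*where $C_2$ is independent of $\kappa$.*

*Proof.* Constants hidden in $\lesssim$ are independent of $\kappa$. Recall that $\mathcal H(\mathbb T)\simeq\eta$.

The structure $\mathbb T''=\mathbb T'\cap\mathbb T^\kappa$ refines $\mathbb T$ with depth at most $k=k(\kappa)$ and has at most $n$ new split cells. By Lemma 7(b), $\mathcal H(\mathbb T'')\le2\kappa\mathcal H(\mathbb T)$. Let $U''$ be its Galerkin solution and put $w=U''-U$. Then $\|e-w\|_a\lesssim\kappa\eta$ and $Rw=0$.

By Lemma 8, $w=(I-R)Lc$ for a $Cn$-sparse vector $c$ with $\|c\|\le C_k\eta$. Apply Lemma 12 with $\epsilon=\kappa/C_k$. We obtain $C_\kappa n$-sparse vectors $c_1,c_2$ with

$$\|e-Lc_1\|_a+\|L^*e-c_2\|\lesssim\kappa\eta .\tag{11}$$

*Two-level indicators.* These are the absolute values of distinct entries of $L^*e$. Put into $\mathcal M$ those that lie in the support of $c_2$. By (11), the others have $\ell^2$ norm $\lesssim\kappa\eta$.

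*Volume terms.* By (6) and Lemma 7(a),

$$\zeta(\nu,T;U)\lesssim\mathcal H(\nu,T)+h_T\|(b\nabla e)_\nu\|_T .$$

Put into $\mathcal M$ the at most $n$ leaves of $\mathbb T$ that are split in $\mathbb T'$. On the other leaves, the first term has $\ell^2$ norm at most $\mathcal H(\mathbb T')\lesssim\kappa\eta$.

For the second term, note that $b\in C(\Gamma;L^\infty(D))$. Choose a polynomial $\tilde b$ in $y$ with $\|b-\tilde b\|_\infty\le\kappa$. The set $I_0$ of indices at which $\tilde b\nabla Lc_1$ has a nonzero coefficient has at most $C_\kappa n$ elements. By (11),

$$\sum_{\nu\notin I_0}\|(b\nabla e)_\nu\|^2\le\|b\nabla e-\tilde b\nabla Lc_1\|^2\lesssim\kappa^2\eta^2 .$$

The leaves with $h_T\le\kappa$ also contribute $\lesssim\kappa^2\eta^2$ to the sum of squares. Put into $\mathcal M$ all leaves with $\nu\in I_0$ and $h_T>\kappa$. There are at most $C\kappa^{-d}$ of these for each $\nu$. ∎

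## 7. Instance optimality

The usual optimality proof compares each step with the overlay of the current mesh and a competitor. This charges the same part of the competitor many times. We first intersect the competitor with a *later iterate of the algorithm*, so that each of its cells is charged only a bounded number of times.

*Proof of Theorem 3.* Write $\mathcal H_j=\mathcal H(\mathbb T_j)$, which is positive because $f\ne0$. Fix $\kappa<1$ with $C_2^2\kappa^2\le1-\theta'^2$. The set in Proposition 13 then satisfies $\eta(\mathcal M)\ge\theta'\eta$. By the marking rule,

$$\#\mathcal M_j\lesssim\#(\mathbb T'\setminus\mathbb T_j)\qquad\text{whenever }\mathbb T'\supset\mathbb T_j\text{ and }\mathcal H(\mathbb T')\le\kappa\mathcal H_j .\tag{12}$$

By Theorem 2, there is a fixed $m$ with $\mathcal H_{j+m}\le\frac\kappa2\mathcal H_j$ for all $j$.

Let $\mathbb T$ be any structure with $\mathcal H(\mathbb T)\le\frac\kappa2\mathcal H_\ell$. It is nonempty, by monotonicity of $\mathcal H$. For $j<\ell$ put

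$$\mathbb T'=\mathbb T_j\cup(\mathbb T\cap\mathbb T_{j+m}).$$

Lemma 7(b) gives $\mathcal H(\mathbb T')\le\mathcal H(\mathbb T)+\mathcal H_{j+m}\le\kappa\mathcal H_j$. Hence (12) yields

$$\#\mathcal M_j\lesssim\#\big(\mathbb T\cap(\mathbb T_{j+m}\setminus\mathbb T_j)\big).$$

The sets $\mathbb T_j$ increase, so a given cell belongs to $\mathbb T_{j+m}\setminus\mathbb T_j$ for at most $m$ values of $j$. Therefore

$$\sum_{j<\ell}\#\mathcal M_j\lesssim m\,\#\mathbb T .$$

By (3), each marked item requires either one activation or boundedly many bisections with closure. Applying (F1) to each index gives

$$\#\mathbb T_\ell\lesssim1+\sum_{j<\ell}\#\mathcal M_j\lesssim\#\mathbb T .$$

Thus there is $C$ such that $\mathcal H(\mathbb T)\le\frac\kappa2\mathcal H_\ell$ implies $N(\mathbb T_\ell)<C\,N(\mathbb T)$. Since $\mathcal H\simeq\mathcal E$, the theorem follows by contraposition. ∎

## 8. The rate for affine coefficients

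*Proof of Corollary 4.* Normalise $\|f\|=1$. It suffices to construct, for every $N\ge1$, a structure with $N(\mathbb T)\lesssim N$ and $\mathcal H(\mathbb T)\lesssim N^{-1/d}$. Theorem 3 then gives $N(\mathbb T_j)\lesssim\mathcal E(\mathbb T_j)^{-d}$. By Theorem 2, this is $\lesssim q^{d(\ell-j)}\mathcal E(\mathbb T_\ell)^{-d}$ for $j\le\ell$, and summation over $j$ proves the claim. The construction follows the approach of [11].

**Summability.** Put $c_\nu=\|G(u)_\nu\|+\|f_\nu\|+\|(a\nabla u)_\nu\|$. We show that $\sum c_\nu\lesssim1$.

Choose weights $\rho_m>1$, equal to 2 for all but finitely many $m$, with $\sum\rho_m\|a_m\|_\infty<\inf a_0$. Consider power series $\sum t_\mu y^\mu$ with $\sum\rho^\mu\|t_\mu\|<\infty$. This class is closed under products. By Neumann series, it contains $1/a$ with coefficients in $L^\infty(D)$ and $\nabla u$ with coefficients in $L^2(D)$. It also contains $a$ and $\nabla a$, and hence $G(u)$ and $a\nabla u$.

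The monomial $y^\mu$ has at most $\prod(\mu_m+1)\lesssim\rho^\mu$ nonzero coefficients in the basis $(P_\nu)$, each of modulus at most 1. This proves the summability.

**Spatial approximation.** Let $w\in H^1_0(D)$ with $\Delta w\in L^2(D)$. We recall why $\|w\|_{W^{2,5/4}}\lesssim\|\Delta w\|$. By [20], $\|w\|_{H^{3/2}}\lesssim\|\Delta w\|$. Let $\varrho$ be the distance to the corners of $D$ if $d=2$, or to its edges if $d=3$. Local $H^2$ estimates on balls and half-balls, followed by the fractional Hardy inequality, give

$$\|\varrho^{0.55}\nabla^2w\|\lesssim\|\varrho^{-0.45}\nabla w\|+\|\Delta w\|\lesssim\|\Delta w\| .$$

Since $\varrho^{-0.55}\in L^{10/3}(D)$, Hölder's inequality gives the $W^{2,5/4}$ bound.

For $t>2d/(d+2)$, functions in $W^{2,t}$ are approximated in $H^1$ with error $\lesssim n^{-1/d}\|w\|_{W^{2,t}}$ on suitable meshes with $O(n)$ elements [18]. This applies to $t=5/4$ and $w=u_\nu$. Overlay such a mesh with a uniform mesh of comparable cardinality. The contribution of $\nu$ to $\mathcal H$ is then $\lesssim c_\nu n^{-1/d}$. If $\nu$ is inactive, it is $\lesssim c_\nu$.

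**Allocation.** Use $n_\nu=\lfloor Nc_\nu\rfloor$, and leave $\nu$ inactive if $n_\nu=0$. Then $N(\mathbb T)\lesssim N$, and

$$\mathcal H(\mathbb T)^2\lesssim N^{-2/d}\sum_\nu c_\nu^{2-2/d}\lesssim N^{-2/d},$$

because $2-2/d\ge1$. ∎

## 9. The standard method for the Poisson equation

*Proof of Theorem 5.* There is now a single, always active index. Let $\operatorname{osc}(T)$ be the local oscillation in Theorem 5, and put

$$\mathcal H(T)^2=\min_{v\in\mathcal P_p}\|\nabla(u-v)\|_T^2+\operatorname{osc}(T)^2 .$$

By (F3) and (F4), $\mathcal H\simeq\mathcal E\simeq\eta$, and the method converges linearly. Lemma 7(b) holds unchanged. Lemma 7(c) follows from (F2) and (F4). To apply Section 7, it remains to prove Proposition 13 in this setting.

Enlarge $\Phi$ to include all degrees up to $p+d$. The proofs of Lemmas 11 and 12 are unchanged.

In place of Lemma 8, let $\mathcal T''$ refine $\mathcal T$ with depth at most $k$ and at most $n$ bisections. For $w\in X^p(\mathcal T'')$, let $w^0$ be its Lagrange interpolant on $\mathcal T$. The difference $w-w^0$ vanishes on unrefined elements. On refined elements, inverse estimates give

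$$\|w-w^0\|_{L^\infty(T)}\le C_kh_T^{1-d/2}\|\nabla w\|_T .$$

So the coefficient vector of $w-w^0$ in the scaled Lagrange basis of $\mathcal T''$ is $Cn$-sparse and has norm at most $C_k\|\nabla w\|$. This yields (11) as before.

The usual bubble-function proof of local efficiency tests the residual only with continuous piecewise polynomials of degree at most $p+d$. Expanding these in the Lagrange basis gives

$$\eta(T)\lesssim\sum_{T'\cap T\ne\emptyset}\Big(\operatorname{osc}(T')+\sum_{\phi}|B(e,\phi)|\Big).$$

Here $\phi$ runs over the scaled Lagrange basis functions of $X^{p+d}(\mathcal T)$ whose node lies in $T'$.

Let $\mathcal M$ consist of all $T$ for which this sum involves an element refined in $\mathcal T'$ or a function $\phi$ in the support of $c_2$. Shape regularity gives $\#\mathcal M\le C_\kappa n$, and

$$\eta(\mathcal M^c)\lesssim\mathcal H(\mathcal T')+\|L^*e-c_2\|\lesssim\kappa\eta .$$

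This is Proposition 13, and the argument of Section 7 completes the proof. ∎
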